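\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RCA}{{\sf RCA_0}}
\newcommand{\ACA}{{\sf ACA_0}}
\newcommand{\ACAprime}{{\sf ACA'_0}}
\newcommand{\ACAplus}{{\sf ACA^+_0}}
\newcommand{\RT}{{\sf RT}}
\newcommand{\HT}{{\sf HT}}
\newcommand{\HTP}{{\sf HT}^{\leq 2}}
\newcommand{\FU}{{\rm FU}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\adr}{\operatorname{adr}}

\begin{document}

\title{An Arithmetical Proof of Hindman's Theorem for Pairs via Relatively Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
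\maketitle

\begin{abstract}
We prove that every finite colouring of the positive integers admits an infinite set, arithmetical in the colouring, whose elements and sums of two distinct elements all have the same colour. For each fixed number of colours the proof can be carried out in $\ACA$. With four or more colours the statement is therefore equivalent to Ramsey's theorem for triples. The previous upper bound, $\ACAplus$, was inherited from the full finite sums theorem, which our proof avoids.
\end{abstract}

\section{Introduction}
\label{sec-intro}

The computational content that can be recovered from a theorem depends on the proofs that we have for it. Ramsey's theorem is a good illustration. The tree argument of Erd\H{o}s and Rado needs only arithmetical comprehension, and Oliva and Powell \cite{OP} chose it for this reason when they extracted a program built from products of selection functions of the lowest type.

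Hindman's finite sums theorem \cite{Hindman} has been much harder to analyse. The classical upper bound, due to Blass, Hirst and Simpson \cite{BHS}, iterates arithmetical comprehension infinitely often. No better bound has been available even for its first non-trivial instance, which concerns sums of at most two terms. This instance looks very close to Ramsey's theorem. Given a colouring of the positive integers, Ramsey's theorem yields a sequence in which all the terms $n_i$ have one colour and all the sums $n_i+n_j$, $i\neq j$, have one colour. The entire difficulty is to make the two colours agree. In 2003 Hindman, Leader and Strauss \cite[Question 12]{HLS} asked whether this can be done by an argument that does not also prove the finite sums theorem. The logical side of the question, that of finding the axioms needed and the complexity of the solutions, was pursued in \cite{Blass,DJSW,CKLZ}.

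In this article we give a proof which is specific to sums of two terms, and show that it needs only finitely many applications of arithmetical comprehension. For every fixed number $k\geq 4$ of colours this determines the exact strength of the statement.

Section \ref{sec-setting} states a dichotomy for colourings of finite sets and translates it into dynamical language. Section \ref{sec-tools} constructs a measure and a distance from the colouring. In Section \ref{sec-proof} we use them to prove the dichotomy and the main theorem, and in Section \ref{sec-games} we describe the argument in terms of games.

\subsection{Preliminaries}

We use the subsystems $\RCA$ and $\ACA$ of second order arithmetic as in \cite{Simpson}, and write $X^{(n)}$ for the $n$th Turing jump of $X$. The system $\ACAprime$ extends $\ACA$ by the assertion that $X^{(n)}$ exists for all $X$ and $n$, and $\ACAplus$ by the assertion that $X^{(\omega)}$ exists for all $X$. The arithmetical sets form a model of $\ACAprime$ but not of $\ACAplus$.

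Let $\RT^n_k$ be Ramsey's theorem for $n$-element sets and $k$ colours, and let $\RT$ be $\forall n,k\,\RT^n_k$. Over $\RCA$, the statement $\RT^3_2$ is equivalent to $\ACA$, and $\RT$ is equivalent to $\ACAprime$ (see \cite[Section III.7]{Simpson} and \cite[Chapter 6]{Hirschfeldt}).

\subsection{Hindman's theorem for pairs}

We write $\HTP_k$ for the following statement.
\begin{quote}
For every colouring $c$ of the positive integers with $k$ colours there is an infinite set $H$ such that $c$ is constant on
\[ H\cup\{m+n : m,n\in H,\ m\neq n\}. \]
\end{quote}
Such an $H$ is a \emph{solution} for $c$. We write $\HTP$ for $\forall k\,\HTP_k$, and $\HT$ for the finite sums theorem, in which all non-empty sums of distinct elements of $H$ must have the same colour.

\begin{maintheorem}\leavevmode
\begin{itemize}
\item[$(i)$] For every $k$, $\ACA$ proves $\HTP_k$. For $k\geq 4$, the statements $\HTP_k$, $\RT^3_2$ and $\ACA$ are equivalent over $\RCA$.
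\item[$(ii)$] There is an absolute constant $e$ such that every colouring $c$ with $k$ colours has a solution computable from $c^{(ek)}$. In particular, the arithmetical sets form a model of $\HTP$.
\item[$(iii)$] Over $\RCA$, Ramsey's theorem $\RT$ implies $\HTP$.
\end{itemize}
\end{maintheorem}

The implication from $\HTP_4$ to $\ACA$ in $(i)$ is due to Carlucci, Ko{\l}odziejczyk, Lepore and Zdanowski \cite{CKLZ}. Our contribution is the upper bounds.

\subsection{Comparison to existing work}

Blass, Hirst and Simpson \cite{BHS} proved $\HT$ in $\ACAplus$, and showed that computable instances have solutions computable from $\emptyset^{(\omega+1)}$. Blass \cite{Blass} proposed studying sums of bounded length. Dzhafarov, Jockusch, Solomon and Westrick \cite{DJSW} showed that $\HTP_2$ has a computable instance without computable solutions, and that sums of at most three terms with three colours already yield $\ACA$. The lower bound for $\HTP_4$ followed in \cite{CKLZ}. In these works the only upper bound for $\HTP_k$ is the one for $\HT$. Carlucci \cite{Carlucci} found variants provable in $\ACA$ by letting the lengths of the sums depend on the colouring; here they are prescribed to be $1$ and $2$. Recently Liu and Patey \cite{LP} showed that one application of $\HT$ cannot code $\emptyset^{(\omega)}$. That result does not provide arithmetical solutions.

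Several of our ideas have earlier sources. Passing to a family of finite unions on which a colour is missing is a step in Towsner's proof of $\HT$ \cite{Towsner}. Building an infinite sumset while keeping a set of positive measure is the strategy of Kra, Moreira, Richter and Robertson \cite{KMRR}, who showed that a set of positive density contains a \emph{translate} of the pairwise sums of an infinite set. Lemma \ref{lem-measure} adapts Glasner's construction of relatively invariant measures \cite{Glasner}, and Lemma \ref{lem-distance} uses McMahon's method of obtaining continuous pseudometrics from them \cite{McMahon}. We prove both lemmas, since we need to know their logical cost. The new part of the argument is in Lemmas \ref{lem-align}, \ref{lem-near} and \ref{lem-omit}, which turn a failure to build pairwise sums into the loss of a colour on \emph{all} finite sums.

Our results have the following limits. We give no upper bound for sums of three or more terms, and we locate the single sentence $\HTP$ only between $\ACA$ and $\ACAprime$. We prove no lower bound for $\HT$. Thus we supply a proof of the kind sought in \cite{HLS}, and show that $\HTP$ does not imply $\ACAplus$, but a formal separation from $\HT$ is not claimed here.

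\section{A Dynamical Setting for Hindman's Theorem}
\label{sec-setting}

\noindent\textbf{Notation.} Let $\Gamma$ be the group of finite subsets of $\NN$ under symmetric difference, written $+$. Each element is its own inverse, and $g+h=g\cup h$ when $g,h$ are disjoint. A \emph{block sequence} is a sequence $B=(b_t)_{t\in\NN}$ of non-empty elements of $\Gamma$ with $\max b_t<\min b_{t+1}$. We write $\FU(B)$ for the set of non-empty finite unions of its terms, and $\FU^{\leq 2}(B)$ for the set of unions of one or two terms.

\medskip

The main theorem will follow by applying the next result at most $k-1$ times.

\begin{theorem}[Dichotomy]\label{thm-dichotomy}
The following is provable in $\ACA$. For every $k$ and every $c\colon\Gamma\to\{0,\ldots,k-1\}$ there is a block sequence $B$ such that either
\begin{itemize}
\item[$(a)$] $c$ is constant on $\FU^{\leq 2}(B)$, or
\item[$(b)$] one of the $k$ colours does not occur on $\FU(B)$.
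\end{itemize}
\end{theorem}

We first prove this as ordinary mathematics, and formalise the proof in Section \ref{subsec-formal}. Fix $k$ and $c$.

A \emph{flow} is a non-empty compact metric space on which $\Gamma$ acts by homeomorphisms. Products carry the diagonal action. A \emph{subflow} is a non-empty closed invariant subset, and a flow is \emph{minimal} if it has no proper subflow. Every flow has a minimal subflow. We write $g_t\to\infty$ if each element of $\Gamma$ occurs only finitely often in the sequence $(g_t)$. For a point $\xi$ of a flow, the limits of the convergent sequences $g_t\xi$ with $g_t\to\infty$ form a subflow $\omega(\xi)$.

\begin{definition}[The flow of colourings]
Let $\Omega=\{0,\ldots,k-1\}^\Gamma\times 2^\NN$, with the action
\[ g(f,a)=(\lambda h.f(g+h),\ a+g), \]
where $a$ is regarded as a subset of $\NN$. The \emph{colour} and the \emph{address} of a point are $\col(f,a)=f(\emptyset)$ and $\adr(f,a)=a$. Let $x=(c,\emptyset)$.
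\end{definition}

Both $\col$ and $\adr$ are continuous, and
\begin{equation}\label{eq-orbit}
\col(gx)=c(g),\qquad \adr(gx)=g.
\end{equation}
The address will ensure that the sequences we build are block sequences. Note that the flow $2^\NN$ of addresses is minimal.

Let $\Prob$ be the flow of Borel probability measures on $\Omega$, with the weak topology and the action $(g\nu)(gE)=\nu(E)$. Enumerate the clopen subsets of $\Omega$ as $U_0,U_1,\ldots$. The map $\nu\mapsto(2^{-j}\nu(U_j))_j$ embeds $\Prob$ affinely and homeomorphically into $\ell^2$, and $\|\cdot\|$ will denote the resulting Hilbert norm.

\begin{lemma}\label{lem-basic}\leavevmode
\begin{itemize}
\item[$(i)$] A continuous equivariant map from a flow to a minimal flow is onto.
\item[$(ii)$] An invariant upper semicontinuous real function on a minimal flow is constant.
\item[$(iii)$] Let $P$ be a compact metric space, let $E\subseteq\Omega\times P$ be closed, and put $E_p=\{y:(y,p)\in E\}$. Then $(p,\nu)\mapsto\nu(E_p)$ is upper semicontinuous.
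\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ The image is a subflow. $(ii)$ For each point $\xi$, the set $\{f\geq f(\xi)\}$ is a subflow, and hence is the whole flow. $(iii)$ If $E\neq\emptyset$, the function is the decreasing limit of the continuous functions
\begin{equation}\label{eq-approx}
(p,\nu)\mapsto\int\max\{0,\,1-m\cdot{\rm dist}((y,p),E)\}\,d\nu(y).
\end{equation}
If $E=\emptyset$ it is zero.
\end{proof}

\section{Relatively Invariant Measures}
\label{sec-tools}

The terms of a block sequence tend to $\emptyset$ in $2^\NN$, so we need a measure on the points with empty address. No such measure is invariant. We therefore let the measure move, and treat it as an additional coordinate of $x$.

\subsection{Choosing the measure}

\begin{lemma}\label{lem-measure}
There are a measure $\nu_0\in\Prob$, concentrated on the points with empty address, and a minimal subflow $W\subseteq\omega(x,\nu_0)$ such that
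\[ (y,\nu_0)\in W\quad\mbox{for every }y\in\supp\nu_0. \]
\end{lemma}
\begin{proof}
Fix a minimal subflow $Y\subseteq\omega(x)$. Let $\Prob_Y$ consist of the measures supported in $Y$ and concentrated on a single address. This is a subflow of $\Prob$, and the address of a measure defines a continuous equivariant map $\Prob_Y\to 2^\NN$. The function
\[ r(\nu)=\sup_{g\in\Gamma}\|g\nu\|^2 \]
is invariant and lower semicontinuous. It has a least value $r_0$ on $\Prob_Y$, and the measures attaining this value form a subflow. Let $M$ be a minimal subflow of it. By Lemma \ref{lem-basic}$(i)$ some $\nu_0\in M$ has empty address.

By compactness $\omega(x,\nu_0)$ projects onto $\omega(x)$, so we can choose a minimal subflow
\[ W\subseteq\omega(x,\nu_0)\cap(Y\times M). \]
It projects onto $Y$. The two coordinates of any point of $W$ have the same address, since this is a closed invariant condition satisfied by $(x,\nu_0)$.

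There is a probability measure $\theta$ on $W$ with first marginal $\nu_0$. Indeed, take finer and finer finite clopen partitions of $\Omega$, put the mass of each cell of positive measure at a point of $W$ above that cell, and pass to a convergent subsequence. For $\theta$-almost every $(y,\nu)$, the address of $\nu$ is empty. Hence
\[ \bar\nu=\frac12\nu_0+\frac12\int\nu\,d\theta(y,\nu) \]
belongs to $\Prob_Y$, and so $r(\bar\nu)\geq r_0$. For every $g$, the formula for the variance in a Hilbert space gives
\begin{align*}
\int\|g\nu-g\nu_0\|^2\,d\theta
&\leq 2\|g\nu_0-g\bar\nu\|^2+2\int\|g\nu-g\bar\nu\|^2\,d\theta\\
&=4\Bigl(\frac12\|g\nu_0\|^2+\frac12\int\|g\nu\|^2\,d\theta-\|g\bar\nu\|^2\Bigr)\\
&\leq 4\bigl(r_0-\|g\bar\nu\|^2\bigr).
\end{align*}
We can therefore choose $g_t$ along which the left side tends to $0$. Pass to a subsequence so that $g_t\nu_0\to\nu_1\in M$ and $g_t\theta\to\theta_1$. Then $\theta_1$ is a measure on $W$ with first marginal $\nu_1$, and $\int\|\nu-\nu_1\|^2\,d\theta_1=0$. Writing $W_\nu=\{y:(y,\nu)\in W\}$, we obtain $\nu_1(W_{\nu_1})=1$.

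The function $\nu\mapsto\nu(W_\nu)$ is invariant and upper semicontinuous, so it is constant on $M$. Thus $\nu_0(W_{\nu_0})=1$, and the closed set $W_{\nu_0}$ contains $\supp\nu_0$.
\end{proof}

Fix such $\nu_0$ and $W$, and put
\[ S=\supp\nu_0,\qquad W^{(2)}=\{(z,z',\nu):(z,\nu)\in W\mbox{ and }(z',\nu)\in W\}. \]

\subsection{An invariant distance}

\begin{definition}\label{def-distance}
For a clopen set $V\subseteq\Omega$, let $N_V\subseteq\Omega\times\Omega\times\Prob$ be the set of limits of convergent sequences
\[ g_t(x,v_t,\nu_0),\qquad g_t\to\infty,\quad v_t\in V\cap S. \]
Let $N_V[z,\nu]=\{y:(y,z,\nu)\in N_V\}$. For $(z,z',\nu)\in W^{(2)}$ define
\[ d_V(z,z';\nu)=\nu\bigl(N_V[z,\nu]\mathbin{\triangle}N_V[z',\nu]\bigr),
\qquad d=\sum_j 2^{-j}d_{U_j}. \]
\end{definition}

\begin{lemma}\label{lem-distance}
The function $d$ is continuous and invariant on $W^{(2)}$, and $d(\cdot,\cdot;\nu)$ is a pseudometric on each $W_\nu$.
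\end{lemma}
\begin{proof}
It suffices to treat each $d_V$. The set $N_V$ is closed and invariant, so only continuity needs proof. By Lemma \ref{lem-basic}, $\nu(N_V[z,\nu])$ has a constant value $m$ for $(z,\nu)\in W$. Therefore
\begin{align*}
d_V(z,z';\nu)&=2\nu\bigl(N_V[z,\nu]\cup N_V[z',\nu]\bigr)-2m\\
&=2m-2\nu\bigl(N_V[z,\nu]\cap N_V[z',\nu]\bigr).
\end{align*}
By Lemma \ref{lem-basic}$(iii)$ the first expression is upper semicontinuous and the second is lower semicontinuous.
\end{proof}

The usual dynamical proof of $\HT$ finds a point of a minimal subflow which is proximal to $x$. We shall need this only with respect to $d$. Since $d$ is invariant, sequential compactness is enough to find such a point.

\begin{lemma}[Alignment]\label{lem-align}
There is $y_0\in S$ such that the set
\[ A=\{(y,y',\nu)\in\omega(x,y_0,\nu_0)\cap W^{(2)} : d(y,y';\nu)=0\} \]
is mapped onto $W$ both by $(y,y',\nu)\mapsto(y,\nu)$ and by $(y,y',\nu)\mapsto(y',\nu)$.
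\end{lemma}
\begin{proof}
Pick $y\in S$. By Lemma \ref{lem-measure} there are $g_t\to\infty$ with $g_t(x,\nu_0)\to(y,\nu_0)$. Every clopen neighbourhood of $y$ has positive $\nu_0$-measure, and hence meets $\supp g_t\nu_0=g_tS$ for all large $t$. So there are $v_t\in S$ with $g_tv_t\to y$. Pass to a subsequence along which $v_t$ converges to some $y_0\in S$, and then to one along which $g_ty_0$ converges to some $y'$.

Now $(y,y',\nu_0)$ is the limit of $g_t(x,y_0,\nu_0)$. It is also the limit of the points $g_t(v_t,y_0,\nu_0)$ of $W^{(2)}$. By Lemma \ref{lem-distance},
\[ d(y,y';\nu_0)=\lim_t d(g_tv_t,g_ty_0;g_t\nu_0)=\lim_t d(v_t,y_0;\nu_0)=0. \]
Thus $A$ is non-empty. It is closed and invariant, so Lemma \ref{lem-basic}$(i)$ applies to both maps.
\end{proof}

\section{An Arithmetical Proof of Hindman's Theorem for Pairs}
\label{sec-proof}

Fix $y_0$ and $A$ as in Lemma \ref{lem-align}. Call the colour of $y_0$ \emph{red}, and let $R\subseteq\Omega$ be the clopen set of red points. We first try to satisfy alternative $(a)$ of Theorem \ref{thm-dichotomy} in red, by a greedy construction. If this construction is obstructed everywhere, we use the obstructions to satisfy $(b)$, with red as the missing colour.

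\subsection{Building a monochromatic sequence}

\begin{definition}
A \emph{condition} is a clopen set $V\subseteq R$ with $\nu_0(V)>0$. It is \emph{stuck} if there is no non-empty $g\in\Gamma$ such that
\[ gx\in V\quad\mbox{and}\quad\nu_0(V\cap gR)>0. \]
\end{definition}

\begin{lemma}\label{lem-greedy}
If some condition contains no stuck condition, then there is a block sequence $B$ such that every element of $\FU^{\leq 2}(B)$ is red.
\end{lemma}
\begin{proof}
Let $V_0$ be such a condition. Given a condition $V_t\subseteq V_0$, choose a non-empty $b_t$ with $b_tx\in V_t$ and $\nu_0(V_t\cap b_tR)>0$, and put
\[ V_{t+1}=V_t\cap b_tR\cap\{y:\adr(y)\cap[0,\max b_t]=\emptyset\}. \]
The last of the three sets has $\nu_0$-measure $1$, so $V_{t+1}$ is a condition.

By (\ref{eq-orbit}) each $b_t$ is red. If $s<t$ then $b_tx\in V_{s+1}$. Hence $\min b_t>\max b_s$ and $(b_s+b_t)x\in R$, so $b_s\cup b_t$ is red.
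\end{proof}

\subsection{Omitting a colour}

Throughout this subsection we assume that \emph{every condition contains a stuck condition}.

Call a subset $Q$ of $W$ \emph{saturated} if $(z,\nu)\in Q$ and $d(z,z';\nu)=0$ imply $(z',\nu)\in Q$. Let
\[ O=\{(z,\nu)\in W:\mbox{there is no }z'\in W_\nu\cap R\mbox{ with }d(z,z';\nu)=0\}. \]
This set is saturated. It is open in $W$, because its complement is a projection of the compact set $\{(z,z',\nu)\in W^{(2)}:z'\in R,\ d(z,z';\nu)=0\}$. Since $d$ is invariant, the translates of $O$ are also open and saturated.

\begin{lemma}\label{lem-near}
Every saturated open subset of $W$ which contains $(y_0,\nu_0)$ meets $O$.
\end{lemma}
\begin{proof}
Let $Q$ be such a set. In this proof $d(z,z')$ abbreviates $d(z,z';\nu_0)$. By saturation and compactness there is $\varepsilon>0$ such that the closed set
\[ D=\{z\in W_{\nu_0}:d(z,y_0)\leq 2\varepsilon\} \]
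satisfies $D\times\{\nu_0\}\subseteq Q$. As $y_0\in S\cap R$, all sufficiently small clopen neighbourhoods of $y_0$ are conditions. By our assumption and the continuity of $d$, there is a stuck condition $V$ with
\begin{equation}\label{eq-small}
d(v,y_0)\leq\varepsilon\quad\mbox{for all }v\in V\cap S.
\end{equation}
Put $\delta=\nu_0(V)>0$. We first observe that
\begin{equation}\label{eq-stuck}
N_V\cap(V\times R\times\Prob)=\emptyset.
\end{equation}
Otherwise, as $V$ and $R$ are open, there would be $g\neq\emptyset$ and $v\in V\cap S$ with $gx\in V$ and $gv\in R$. Then $V\cap gR$ would be a neighbourhood of $v\in S$, and so would have positive measure. This is impossible because $V$ is stuck.

Next we claim that for every $y\in V\cap S$,
\begin{equation}\label{eq-mass}
\nu_0\bigl(\{z\in D:(y,z,\nu_0)\in N_V\}\bigr)\geq\delta.
\end{equation}
Since $(y,\nu_0)\in W$, Lemma \ref{lem-align} gives $y'$ and $g_t\to\infty$ with
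\[ g_t(x,y_0,\nu_0)\to(y,y',\nu_0)\quad\mbox{and}\quad d(y,y')=0. \]
Let $L$ be the closed set of subsequential limits of sequences $g_tv_t$ with $v_t\in V\cap S$. A clopen set $U\supseteq L$ contains $g_t(V\cap S)$ for all large $t$, so $\nu_0(U)=\lim_t(g_t\nu_0)(U)\geq\delta$. Hence $\nu_0(L)\geq\delta$. Let $z\in L$. Then $(y,z,\nu_0)\in N_V$ by definition. Moreover $(z,y',\nu_0)$ is a limit of points $g_t(v_t,y_0,\nu_0)\in W^{(2)}$, so $z\in W_{\nu_0}$, and $d(z,y')\leq\varepsilon$ by (\ref{eq-small}) and Lemma \ref{lem-distance}. Therefore
\[ d(z,y_0)\leq d(z,y')+d(y',y)+d(y,y_0)\leq 2\varepsilon. \]
This shows that $L\subseteq D$, and proves (\ref{eq-mass}).

It follows that the closed set
\[ \{(y,z)\in(V\cap S)\times D:(y,z,\nu_0)\in N_V\} \]
has $\nu_0\times\nu_0$-measure at least $\delta^2$. By Fubini's theorem there is $z\in D$ with $\nu_0(V\cap N_V[z,\nu_0])>0$. Suppose that $z'\in W_{\nu_0}$ and $d(z,z')=0$. Then $d_V(z,z';\nu_0)=0$, so $V\cap N_V[z',\nu_0]$ also has positive measure. In particular it is non-empty, and (\ref{eq-stuck}) gives $z'\notin R$. Thus $(z,\nu_0)\in O\cap Q$.
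\end{proof}

\begin{lemma}\label{lem-omit}
There is a block sequence $B$ such that no element of $\FU(B)$ is red.
\end{lemma}
\begin{proof}
We choose $b_0,b_1,\ldots$ so that every non-empty union $h$ of the chosen terms satisfies
\begin{equation}\label{eq-invariant}
hx\notin R\quad\mbox{and}\quad h(y_0,\nu_0)\in O.
\end{equation}
Suppose that $b_0,\ldots,b_{t-1}$ have been chosen. Let $F$ be the set of their non-empty unions, and let $m$ bound their elements. The set
\[ Q=\{(z,\nu)\in W:\adr(z)\cap[0,m]=\emptyset\}\cap\bigcap_{h\in F}hO \]
is open in $W$ and contains $(y_0,\nu_0)$. It is saturated, since all points of any one $W_\nu$ have the same address. By Lemma \ref{lem-near} there is $(z,\nu)\in Q\cap O$, and by Lemma \ref{lem-align} there is $y$ with $(y,z,\nu)\in A$.

For each $h\in F\cup\{\emptyset\}$ we have $h(z,\nu)\in O$ and $d(hz,hy;h\nu)=0$, and hence $hy\notin R$. Also $\adr(y)\cap[0,m]=\emptyset$. These are finitely many open requirements on the point $(y,(z,\nu))$ of $\Omega\times W$. As $(y,z,\nu)\in\omega(x,y_0,\nu_0)$, they are satisfied by $b_t(x,y_0,\nu_0)$ for some non-empty $b_t$. Then $\min b_t>m$, and (\ref{eq-invariant}) holds for $h\cup b_t$ whenever $h\in F\cup\{\emptyset\}$. This completes the recursion, and the conclusion follows from (\ref{eq-orbit}).
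\end{proof}

\subsection{Formalising the construction}
\label{subsec-formal}

\begin{proof}[Proof of Theorem \ref{thm-dichotomy}]
Lemmas \ref{lem-greedy} and \ref{lem-omit} prove the dichotomy. It remains to check that the proof is available in $\ACA$.

\medskip\noindent (A) \textbf{Spaces.} We code points, closed sets and continuous functions as in \cite{Simpson}. A measure on $\Omega$ is coded by its values on the clopen sets, so $\Prob$ is the closed subset of $[0,1]^\NN$ defined by normalisation and finite additivity. The measures $\theta$ and $\theta_1$ are coded in the same way by their integrals against a countable dense family of continuous functions. All the ambient spaces are effectively compact, and the actions are computable uniformly in $g$.

\medskip\noindent (B) \textbf{Compactness.} In $\ACA$ every sequence in such a space has a convergent subsequence \cite[Section III.2]{Simpson}. Whether a closed set is empty, and whether it meets a given basic open set, are arithmetical in its code. One can therefore form a dense sequence in a non-empty closed set, its distance function, and its projections. The sets $\omega(\xi)$, $S$ and $N_V$ are obtained by arithmetical comprehension, as the complements of the unions of suitable basic open sets. For $N_V$ these are the basic open sets which meet $g(\{x\}\times(V\cap S)\times\{\nu_0\})$ for only finitely many $g$. This definition is uniform in $V$, so one comprehension yields the entire sequence $(N_{U_j})_j$.

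\medskip\noindent (C) \textbf{Minimal objects.} To find a minimal subflow, run through the basic open sets, and delete the union of the translates of the current one whenever this leaves a non-empty set. Each decision concerns the original closed set and finitely many deletions, so a single arithmetical oracle makes all of them. The intersection is non-empty by compactness, and is covered by the translates of every basic open set that meets it. It is therefore minimal. We use this procedure three times, for $Y$, $M$ and $W$. The number $r_0$ is the infimum of the arithmetical set of rationals $q$ for which the closed set $\{\nu\in\Prob_Y:\forall g\ \|g\nu\|^2\leq q\}$ is non-empty. It is attained by compactness.

\medskip\noindent (D) \textbf{Measure theory.} We need only integrals of continuous functions and measures of closed sets. The measure of a closed subset of $\Omega$ or $\Omega^2$ is the limit of the measures of its decreasing clopen approximations. For closed $E,E'$ we read $\nu(E\mathbin{\triangle}E')$ as $\nu(E\cup E')-\nu(E\cap E')$. The identities and inequalities used above follow from their clopen versions by taking limits. By (\ref{eq-approx}) and the proof of Lemma \ref{lem-distance}, each $d_V$ is both a decreasing and an increasing limit of continuous functions on $W^{(2)}$. The convergence is uniform by compactness. This gives codes for the $d_V$, uniformly in $V$, and hence for $d$, $A$ and $O$.

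The use of Fubini's theorem also reduces to finite sums. Let $E$ be the closed set to which it was applied, and let $E^m$ be its decreasing clopen approximations. By (\ref{eq-mass}) each $E^m$ has product measure at least $\delta^2$, so there is $z_m$ with $\nu_0(\{y:(y,z_m)\in E^m\})\geq\delta^2$. A limit point $z$ of the $z_m$ satisfies this inequality for every $m$. Hence $\nu_0(\{y:(y,z)\in E\})\geq\delta^2$.

\medskip\noindent (E) \textbf{The two recursions.} All the objects $\nu_0,W,d,y_0,A,O$ are fixed before the recursions begin. Being stuck is an arithmetical property of the finite code of a clopen set. In Lemma \ref{lem-greedy} we take the least suitable $b_t$. In Lemma \ref{lem-omit} we take the least $b_t$, lying above the earlier terms, which preserves (\ref{eq-invariant}). The auxiliary points in that proof serve only to show that such a $b_t$ exists. Both requirements are arithmetical in the fixed objects, so arithmetical comprehension and induction yield the sequence $B$.
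\end{proof}

\subsection{Final arguments}

\begin{proof}[Proof of the Main Theorem]
We prove the upper bounds for colourings of $\Gamma$, where a solution is a block sequence $B$ with $\FU^{\leq 2}(B)$ monochromatic. This suffices. Given a colouring of the positive integers, give each non-empty $g$ the colour of $\sum_{i\in g}2^i$, and colour $\emptyset$ arbitrarily. A solution $B$ then yields the solution $\{\sum_{i\in b_t}2^i:t\in\NN\}$.

$(i)$ We use induction on $k$ in the metatheory. The case $k=1$ is trivial. For $k>1$ apply Theorem \ref{thm-dichotomy}. In case $(a)$ we are done. In case $(b)$, the colouring
\[ c'(g)=c\Bigl(\bigcup_{t\in g}b_t\Bigr)\qquad(g\neq\emptyset) \]
uses at most $k-1$ colours, and we give $\emptyset$ one of these. If $(g_s)_s$ is a solution for $c'$ then $(\bigcup_{t\in g_s}b_t)_s$ is a solution for $c$. Thus $\ACA$ proves $\HTP_k$. The equivalences follow from the theorem of \cite{CKLZ} that $\HTP_4$ implies $\ACA$ over $\RCA$.

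$(ii)$ There is an integer $e$ such that $\ACA$ proves Theorem \ref{thm-dichotomy} with the additional requirement $B\leq_T c^{(e)}$. This is a standard compactness argument. If there were no such $e$, some model of $\ACA$ would contain $k$ and $c$ for which no suitable $B$ is computable from any $c^{(e)}$ with $e$ standard. The sets computable from these jumps would form a model of $\ACA$ with the same numbers. Since $(a)$ and $(b)$ are arithmetical, Theorem \ref{thm-dichotomy} would fail in that model. Each of the at most $k-1$ steps in $(i)$ therefore costs at most $e$ jumps.

$(iii)$ Work in $\ACAprime$. Given $k$ and $c$, form the sequence of jumps up to $c^{(ek)}$. For $j<k$ consider the assertion that $c^{(ej)}$ computes a block sequence $B$ which either is a solution or has at most $k-j$ colours on $\FU(B)$. This assertion is arithmetical in the sequence of jumps. It holds for $j=0$, and it passes from $j$ to $j+1$ by the form of Theorem \ref{thm-dichotomy} obtained in $(ii)$. By induction it holds for $j=k-1$, which gives a solution.
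\end{proof}

In particular, the tools used for Ramsey's theorem in \cite{OP} suffice for Hindman's theorem for pairs.

\begin{corollary}
$\HTP$ is provable in Peano arithmetic in all finite types together with $\Pi^0_1$ countable choice for numbers. The dialectica interpretation of its negative translation is realised in G\"odel's ${\rm T}$ extended by the product of selection functions of the lowest type.
\end{corollary}
\begin{proof}
This theory has arithmetical comprehension and full induction, so it proves $\ACAprime$, and hence $\HTP$. The product of selection functions realises the interpretation of $\Pi^0_1$ countable choice \cite[Section 3.2]{OP}, so the second claim follows from the soundness of the interpretation.
\end{proof}

\section{A Game-Theoretic Reading of the Proof}
\label{sec-games}

Consider two games in which, at every round, an opponent names a number and we reply with a non-empty finite set lying above that number and above our earlier moves. We win the \emph{pair game} if all unions of one or two of our moves are red. We win the \emph{avoidance game} if no non-empty union of our moves is red. The proof gives an arithmetical winning strategy in one of the two games: the opponent's number is simply included in the restriction on addresses.

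In the pair game, a condition $V$ records the obligations created by our earlier moves, and our strategy is to keep its measure positive. A stuck condition is a position at which this strategy has no move. In the avoidance game, the obligations are recorded by a saturated neighbourhood $Q$ of $(y_0,\nu_0)$. Lemma \ref{lem-near} connects the games, by turning a stuck position close to $y_0$ in the first into a legal move in the second.

Neither strategy revises $\nu_0$, $d$ or $y_0$ during play. These objects are recomputed only after a colour has been eliminated, and this is why finitely many jumps suffice.

\end{document}
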